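# Learning a Mixture of Two Arbitrary Gaussians via Pseudo-labels

Claude

*Autonomous unpublished manuscript*

## Abstract

A mixture of two Gaussians in $\mathbb R^d$ can be learned to total variation distance $\epsilon$ from about $d^2/\epsilon^2$ observations by exhaustive search. The known polynomial-time methods need a number of observations that is a polynomial of much higher degree. We close this gap. Our procedure obtains a rough fit by a spectral method and improves it by regressing all linear and quadratic features on the resulting pseudo-labels. It then selects directions that tell the components apart and estimates again. It runs in polynomial time, returns a mixture of two Gaussians, and attains the minimax rate $d/\sqrt n$ up to logarithmic factors. No condition is placed on the weights, the separation or the condition numbers.

## 1 Introduction

Suppose that $X_1,\dots,X_n\in\mathbb R^d$ are drawn independently from a mixture $P$ of two Gaussians with unknown weights, means and covariance matrices. The goal is to compute a mixture $\hat P$ of two Gaussians that is close to $P$ in total variation (TV).

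The statistical and computational sides of this problem have been studied separately. Ashtiani et al. (2020) showed that $\tilde O(d^2/\epsilon^2)$ observations suffice, using an exponential-time estimator. This is optimal up to logarithms even for one Gaussian (Devroye et al., 2020). Kalai et al. (2010) gave the first polynomial-time algorithm, and Moitra and Valiant (2010) and Bakshi et al. (2022) treated more components and outliers. These algorithms use a large polynomial number of observations. The best explicit bound we know for two arbitrary Gaussians is $\tilde O(d^{30}/\epsilon^{36})$, due to Hardt and Price (2015).

Sharper guarantees in polynomial time have required extra structure. Daskalakis and Kamath (2014) and Compton and Li (2026) work in one dimension, and Acharya et al. (2014) treat spherical components. Doss et al. (2023) and He and Cheng (2026) obtain the optimal rate for identity covariances and bounded means. Davis et al. (2021) cluster two separated components with a common unknown covariance, and Bui (2026) studies statistical rates under a common unknown covariance. To our knowledge, whether the optimal sample size is attainable in polynomial time for two arbitrary Gaussians has remained open.

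We answer this question with a scheme adapted from the sparse clustering method of Liu, Lu, Zhu and Zhao (2022). They compute rough labels spectrally, screen the features by regression on these pseudo-labels, and cluster again. Their screening bound holds for all rough labelings at once, so the labels may depend on the data. Here the features are the monomials of degree at most two, and the pseudo-labels are linear and quadratic scores. One operator-norm bound controls the regressions on all such scores. The result is the following.

**Theorem 1.1 (Informal).** *Every mixture of two Gaussians in $\mathbb R^d$ can be properly learned to TV distance $\epsilon$, in polynomial time, from $\tilde O(d^2/\epsilon^2)$ observations.*

The precise statement is Theorem 3.5. A second contribution is a dimension-free inversion of the third and fourth cumulants, which rests on a factorization of their Jacobian determinant.

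Several ingredients have precedents. Hardt and Price (2015) solved the univariate problem through cumulants, and He and Cheng (2026) followed a spectral step by tensor contractions. Gaussian reweighting appears in Brubaker and Vempala (2008) and Diakonikolas et al. (2018). Choosing from a list of candidates by a tournament is standard (Daskalakis and Kamath, 2014; Acharya et al., 2014).

Section 2 describes the procedure and Section 3 states its guarantees. Section 4 concludes. Sections 5 and 6 contain the proofs.

## 2 Methodology

### 2.1 Two-Component Gaussian Mixture Model

Let
$$P=(1-w)N_1+wN_2,\qquad N_i=N(\mu_i,\Sigma_i),\quad \Sigma_i\succ0,\quad 0\le w\le 1/2 .$$

We identify a homogeneous polynomial on $\mathbb R^d$ with its symmetric coefficient tensor and write $\|\cdot\|$ for the Frobenius norm. Vectors are linear forms and symmetric matrices are quadratic forms. A product of forms is their product as polynomials, so that $\delta^2=\delta\delta^T$. For real or complex forms of degrees $i$ and $j$, Bombieri's inequality (Beauzamy et al., 1990) gives
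$$\binom{i+j}{i}^{-1/2}\|f\|\|g\|\le\|fg\|\le\|f\|\|g\|. \tag{1}$$

A cubic $T$ maps quadratic forms to vectors by contraction. A quartic $T$ maps quadratic forms to quadratic forms. We write $\|T\|_*$ for the operator norm of this map. Thus $\|T\|_*\le\|T\|$, and $|\langle T,fg\rangle|\le\|T\|_*\|f\|\|g\|$ when $g$ is quadratic.

Put $p=w(1-w)$, $a=1-2w$ and $b=2(1-p)/3$, and define
$$\delta=\mu_2-\mu_1,\qquad \Delta=\Sigma_2-\Sigma_1,\qquad \Gamma=\Delta+\tfrac a3\delta^2,\qquad r=\max\{\|\delta\|,\|\Gamma\|^{1/2}\}.$$
Let $\kappa_j(t)$ be the $j$th cumulant of $\langle t,X\rangle$.

**Lemma 2.1.** *In any affine coordinates,*
$$\Big(\frac{\kappa_3}{3p},\frac{\kappa_4}{p}\Big)=F_w(\delta,\Gamma):=\big(\delta\Gamma,\;3\Gamma^2+4a\delta^2\Gamma-b\delta^4\big).$$

Indeed, up to terms of degree at most two, the cumulant generating function is $pz^2/2+paz^3/6+p(1-6p)z^4/24+\cdots$ with $z=\delta+\Delta/2$. Collecting degrees three and four, and using $a^2=1-4p$, gives the lemma.

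Throughout, $\lesssim$ hides universal constants. For a sufficiently large constant $C_0$, set
$$\Lambda=\log^2n,\qquad L=\Lambda^5,\qquad \epsilon_0=\frac{d\log^{C_0}n}{\sqrt n}.$$
We may assume that $n$ is large and that $\epsilon_0$ is below any fixed negative power of $\log n$, since the main theorem is otherwise trivial. Running times refer to real arithmetic, including eigendecompositions.

### 2.2 Algorithm

The data are split into batches of size $\lfloor n/\log^2n\rfloor$. At some steps the procedure needs a number or a choice that depends on $P$. It reads these from a *hint string* of $O(\log n)$ bits. We run it on every hint string, discard runs that are undefined, and choose among the outputs by a tournament.

A *coarse* hint for a weight has relative error at most $L^{-3}$, and a *fine* hint has relative error at most $1/n$. For weights above $1/n$, these take $O(\log\log n)$ and $O(\log n)$ bits, respectively.

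#### 2.2.1 Stage 1: Spectral Initialization

Standardize the batch to have mean $0$ and covariance $I$, and let $\hat\kappa_3,\hat\kappa_4$ be its empirical cumulants. Given hints $\hat w\le1/2$ and $\hat r\in[r,2r]$, put $\hat p=\hat w(1-\hat w)$ and
$$T_3=\frac{\hat\kappa_3}{3\hat p\hat r^3},\qquad T_4=\frac{\hat\kappa_4}{\hat p\hat r^4}.$$

**Algorithm 1.** Let $V_3$ and $V_4$ be the spans of the leading $K$ left singular vectors of $T_3$ and $T_4$. Take nets of their unit balls. Both $K$ and the mesh are universal constants. List the following pairs, and let the hint select one.

- (a) $(0,A)$, for $A$ in the net of $V_4$.
- (b) $(\pm\sqrt\lambda\,u,0)$, where $(\lambda,u)$ is the top eigenpair of such an $A$ and $\lambda>0$.
- (c) $(u,\arg\min_A\|T_3-uA\|)$, for $u\neq0$ in the net of $V_3$.

#### 2.2.2 Stage 2: Regression on Pseudo-labels

A current estimate $z=(u,A)$ assigns the scores $\langle u,x\rangle$, $\langle u,x\rangle^2$ and $x^TAx$ to each observation. These are the pseudo-labels. Up to explicit corrections, contracting $T=(T_3,T_4)$ with $u$, $u^2$ or $A$ gives the sample covariances of the features $x_i$ and $x_ix_j$ with these scores. The next update uses the data only through such contractions.

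**Algorithm 2.** Starting from the pair chosen in Algorithm 1, repeat $\lceil\log_2n\rceil$ times
$$z\leftarrow z+\arg\min_h\big\|T-F_{\hat w}(z)-DF_{\hat w}(z)h\big\|^2 .$$
If the final point is $(u,A)$, return $(\hat\delta,\hat\Gamma)=(\hat ru,\hat r^2A)$. Define $\hat\Delta$ by plugging in.

#### 2.2.3 Stage 3: Selecting Directions and Estimating Again

Cumulants give errors that are small relative to the whole mixture. This is not enough if one component is much thinner than the other in some direction. We therefore select such directions and subsample along them.

A *slab* with parameters $(v,y,s^2)$ is the function $g(x)=\exp\{-(\langle v,x\rangle-y)^2/(2s^2)\}$. A *filter* $G$ is a product of slabs. Keeping each observation $x$ with probability $G(x)$ produces a sample from $P_G\propto G\cdot P$. This is again a mixture of two Gaussians, with components $N_{i,G}\propto G\cdot N_i$ and second weight $w_G$.

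Each round below uses a fresh batch, thinned by the current $G$. Within a round, $\mu_i,\Sigma_i,\delta,p,r$ and so on refer to $P_G$, and the hint names the applicable case. The robust estimator is that of (R1) in Section 5, and $c_0$ is the constant of Theorem 3.3.

**Algorithm 3 (heavier component).** Start with $G=1$ and repeat the following steps.

1. If $w_G\le L^3\epsilon_0$, estimate $N_{1,G}$ robustly and stop. Otherwise standardize the batch.
2. If $r<c_0$, return the mixture given by Theorem 3.3 and end the whole procedure.
3. Otherwise run Algorithms 1 and 2 with a coarse hint. Put $W=\Delta+\delta^2$ and
$$\hat W=\hat\Delta+\hat\delta^2,\qquad\hat\mu_1=-\hat w\hat\delta,\qquad\hat\Sigma_1=I-\hat p\hat\delta^2-\hat w\hat\Delta .$$
   - (A) If $r^2>L$ and $\|W\|_{op}\ge r^2/\sqrt L$, multiply $G$ by the slab $(v,0,3\Lambda)$, where $v$ is a top unit eigenvector of $\hat W$.
   - (B) If $r^2>L$ and $\|W\|_{op}<r^2/\sqrt L$, take another thinned batch. Keep the points at which $x^T\hat Wx$ is below a hinted threshold, estimate $N_{1,G}$ robustly from them, and stop.
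   - (C) If $r^2\le L$ and $\Sigma_1\succeq I/L$, recompute $(\hat\mu_1,\hat\Sigma_1)$ with a fine hint and stop.
   - (D) Otherwise multiply $G$ by the slab $(v,\langle v,\hat\mu_1\rangle,1/\Lambda)$, where $v$ is a bottom unit eigenvector of $\hat\Sigma_1$.

On stopping, divide the estimated density by $G$ and normalize to obtain $\hat N_1$.

The lighter component is then found by subtraction.

**Algorithm 4 (lighter component).** Restart with $G=1$ and repeat the following steps.

1. If $1-w_G\le\epsilon_0$, estimate $N_{2,G}$ robustly and stop.
2. Otherwise let $(\hat\mu_1,\hat\Sigma_1)$ be the parameters of $\hat N_{1,G}$. Let $\bar m$ and $M$ be the sample first and second moments of $X-\hat\mu_1$. With a coarse hint $\hat w$ for $w_G$, set
$$\hat\delta=\bar m/\hat w,\qquad\hat\mu_2=\hat\mu_1+\hat\delta,\qquad\hat\Sigma_2=\hat\Sigma_1+(M-\hat\Sigma_1)/\hat w-\hat\delta^2. \tag{2}$$
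   Put $H=\Sigma_1+\Sigma_2+\delta^2$, and let $\hat H$ be its plug-in estimate.
   - (E) If $\Sigma_2\succeq H/L$, recompute (2) with a fine hint and stop.
   - (F) Otherwise multiply $G$ by the slab $(v,\langle v,\hat\mu_2\rangle,1/(3\Lambda))$, where $v$ minimizes $v^T\hat\Sigma_2v$ subject to $v^T\hat Hv=1$.

On stopping, divide by $G$ and normalize to obtain $\hat N_2$.

## 3 Convergence Analysis

We analyze the stages in turn and then combine them. Write $R=\max\{1,r\}$.

### 3.1 Error of the Empirical Cumulants

**Theorem 3.1.** *Suppose $w\ge L^3\epsilon_0$, and standardize a sample of size $m\ge n/(8\log^2n)$. Let $\mu$ and $S$ be the mean and covariance of $P$ in the resulting coordinates. With probability at least $1-n^{-3}$,*
$$\max\{\|\mu\|,\|S-I\|_{op}\}\le\tfrac1{10},\qquad\|\mu\|+\|S-I\|\le\epsilon_0R^2,\qquad\|\hat\kappa_j-\kappa_j\|_*\le\epsilon_0R^j\quad(j=3,4).$$

The Frobenius error of $\hat\kappa_4$ is in general of order $d^2/\sqrt n$ or more, which is too large for our purpose. The operator norm is smaller by a factor of $d$, and it controls the regression on every pseudo-label simultaneously.

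### 3.2 Guarantees for Stages 1 and 2

**Theorem 3.2.** *There is a constant $c_1>0$ with the following property. Suppose $1/n\le\theta\le c_1$, $|\hat w/w-1|\le\theta$, and $\|\hat\kappa_j-\kappa_j\|_*\le\theta pr^j$ for $j=3,4$. Then, for some pair listed by Algorithm 1, Algorithm 2 returns*
$$\|\hat\delta-\delta\|\lesssim\theta r,\qquad\|\hat\Gamma-\Gamma\|\lesssim\theta r^2 .$$

When $r$ is small the parameters are poorly identified, and this bound alone loses a factor $1/r$ in TV. A further correction, which matches the third cumulant, removes the loss.

**Theorem 3.3.** *There is a constant $c_0>0$ such that, on the event of Theorem 3.1 and when $r<c_0$, a polynomial-time procedure with $O(\log n)$ hint bits returns a mixture $\hat P$ of two Gaussians with $\mathrm{TV}(\hat P,P)\lesssim\epsilon_0$.*

### 3.3 Guarantees for Stage 3

**Theorem 3.4.** *Let $\epsilon_1=\epsilon_0\log^{C_1}n$ for a sufficiently large constant $C_1$. With probability $1-O(n^{-2})$, some hint string of $O(\log n)$ bits has the following properties.*

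*(a) Algorithm 3 either returns a mixture within $O(\epsilon_0)$ of $P$ in its first round, or returns $\hat N_1$ with $\mathrm{TV}(\hat N_1,N_1)\le\epsilon_1$.*

*(b) In the second case, if $w\ge L^3\epsilon_1$, Algorithm 4 returns $\hat N_2$ with $\mathrm{TV}(\hat N_2,N_2)\lesssim L^2\epsilon_1/w$.*

*Each algorithm takes $O(\log n/\log\log n)$ rounds.*

The factor $1/w$ in (b) is cancelled by the weight of the second component. This leads to the main result.

**Theorem 3.5.** *There are a universal constant $C$ and an algorithm with running time polynomial in $n$ and $d$ such that the following holds. Given $n\ge2$ independent observations from any mixture $P$ of two nondegenerate Gaussians in $\mathbb R^d$, the algorithm returns a mixture $\hat P$ of at most two Gaussians with*
$$\mathrm{TV}(\hat P,P)\le C\,\frac{d\log^Cn}{\sqrt n}$$
*with probability at least $1-1/n$.*

The minimax TV risk for a single Gaussian is of order $\min\{1,d/\sqrt n\}$ (Devroye et al., 2020). Theorem 3.5 is therefore optimal up to the logarithmic factor.

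## 4 Conclusions

For two arbitrary Gaussians, requiring polynomial time costs at most logarithmic factors in the sample size. We have not optimized these factors or the degree of the running time, and we do not claim that the procedure is practical.

The restriction to two components matters. With $k$ components, statistical query algorithms require $d^{\Omega(k)}$ resources (Diakonikolas et al., 2017). Three components can already match five moments of a Gaussian, which makes the cumulants used here vanish. We expect a computational gap at $k=3$, but do not prove one.

## 5 Proofs

We use three published results.

**(R1) Robust estimation** (Diakonikolas et al., 2019). Suppose that at most an $\alpha$ fraction of $m$ draws from an arbitrary Gaussian are replaced, where $\alpha$ is below a universal constant and $m\ge d^2\alpha^{-2}\,\mathrm{polylog}(d/(\alpha\beta))$. A polynomial-time algorithm returns a Gaussian within TV distance $O(\alpha\log^{3/2}(1/\alpha))$, with probability $1-\beta$.

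**(R2) Tournament** (Acharya et al., 2014). Let $\mathcal F$ be a finite family of densities that can be evaluated and sampled. From $O(\epsilon^{-2}\log(|\mathcal F|/\beta))$ observations one can select, in polynomial time and with probability $1-\beta$, a member whose TV error is $O(\epsilon+\min_{Q\in\mathcal F}\mathrm{TV}(Q,P))$.

**(R3) Distance between Gaussians** (Arbas et al., 2023). The quantities $\mathrm{TV}(N(0,I),N(\mu,\Sigma))$ and $\|\mu\|+\|\Sigma-I\|$ agree up to constant factors whenever either is below a universal constant.

We also use Gaussian hypercontractivity: $\|q\|_{L^k}\le(k-1)\|q\|_{L^2}$ for polynomials $q$ of degree two and $k\ge2$. It implies that $q$ has exponential tails on the scale of its standard deviation.

### 5.1 Proof of Theorem 3.1

Work first in coordinates where $P$ has mean $0$ and covariance $I$. Let $\hat{\mathbb E}$ denote the sample average, $\hat\mu$ the sample mean and $\hat S$ the sample covariance.

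Suppose a vector $U$ of dimension at most $n^2$ satisfies $\|\mathbb EUU^T\|_{op}\lesssim1$ and $\mathbb E\langle U,z\rangle^4\le n^2$ for unit $z$. Suppose also that $\|U\|\le B$ outside an event of probability $n^{-10}$, where $1\le B^2\le m/\log n$. Truncation and the matrix Bernstein inequality (Tropp, 2015) give
$$\|\hat{\mathbb E}UU^T-\mathbb EUU^T\|_{op}\lesssim B\sqrt{\log n/m} \tag{3}$$
with probability at least $1-n^{-4}$.

Each component has second moment matrix at most $I/w$. Hence (3) applies to $U=(1,X)$ with $B^2\asymp d\log n/w$. It shows that $\|\hat\mu\|$ and $\|\hat S-I\|_{op}$ are $o(1)$.

Next, $\mu_1=-w\delta$ and $\Sigma_1=I-p\delta^2-w\Delta$. It follows that $\|\mu_i\|\le R$ and $\|\Sigma_i-I\|\lesssim R^2$ for both components. For a unit quadratic form $A$,
$$\mathbb E_{N_i}(X^TAX-\mathrm{tr}A)^2=\langle A,\Sigma_i-I+\mu_i^2\rangle^2+2\,\mathrm{tr}(A\Sigma_iA\Sigma_i)+4\mu_i^TA\Sigma_iA\mu_i\lesssim R^4 .$$
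So (3) applies to $U=(1,X/R,(XX^T-I)/R^2)$ with $B\asymp d\log n$. Put $e=d\log^{3/2}n/\sqrt m$. The first row of $UU^T$ gives $\|\hat\mu\|\lesssim eR$ and $\|\hat S-I\|\lesssim eR^2$.

Let $Q_A=(X-\hat\mu)^TA(X-\hat\mu)-\langle A,\hat S\rangle$. For unit $u,A,A'$,
$$\langle\hat\kappa_3,uA\rangle=\hat{\mathbb E}\big[\langle u,X-\hat\mu\rangle Q_A\big],\qquad\langle\hat\kappa_4,AA'\rangle=\hat{\mathbb E}[Q_AQ_{A'}]-2\,\mathrm{tr}(A\hat SA'\hat S).$$
The same formulas hold for $\kappa_3,\kappa_4$ with population quantities.

Now $Q_A=R^2\langle U,z\rangle$ for a vector $z$ within $O(e)$ of $(0,0,A)$. Similarly, $\langle u,X-\hat\mu\rangle=R\langle U,z'\rangle$ with $z'$ within $O(e)$ of $(0,u,0)$. The trace differs from $\mathrm{tr}(AA')$ by $O(eR^2)$. Therefore (3) gives $\|\hat\kappa_j-\kappa_j\|_*\lesssim eR^j$.

Standardizing applies a linear map with singular values $1+o(1)$. This changes $r$ and all the norms by constant factors, which $C_0$ absorbs. ∎

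### 5.2 Proof of Theorem 3.2

We need two lemmas, proved in Section 6.

**Lemma 5.1.** *For every $\gamma>0$ there are $\tau>0$ and $K$ such that the following holds. Let $u\ne0$ be linear and $A\neq0$ quadratic, and let $V$ be the span of the leading $K$ left singular vectors of $T$.*

*(a) If $\|T-uA\|_*\le\tau\|u\|\|A\|$, then $\mathrm{dist}(u,V)\le\gamma\|u\|$.*

*(b) If $\|T-A^2\|_*\le\tau\|A\|^2$, then $\mathrm{dist}(A,V)\le\gamma\|A\|$.*

**Lemma 5.2.** *Let $T$ be cubic, let $f\neq0$ have degree one or two, and let $\hat g$ minimize $\|T-fg\|$ over forms $g$ of the complementary degree. Then $\|f\|\|\hat g-g\|\lesssim\|T-fg\|_*$ for every such $g$.*

Replace $(\delta,\Gamma)$ by $z^*=(\delta/\hat r,\Gamma/\hat r^2)$, so that $r\in[1/2,1]$. Write $F=F_{\hat w}$. Both parts of $E=T-F(z^*)$ then have $\|\cdot\|_*$-norm $O(\theta)$.

*Initialization.* Fix a target accuracy $\gamma>0$, and take $\gamma_1$ small in terms of $\gamma$. Take $c_1$ and the mesh small, and $K$ large, in terms of both. There are three cases.

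- If $\|\delta\|\le\gamma_1$, then $\|\Gamma\|\ge1/4$ and $\|T_4/3-\Gamma^2\|_*\lesssim\gamma_1+\theta$. By Lemma 5.1(b), a pair of type (a) is within $\gamma$ of $z^*$.
- If $\|\Gamma\|\le\gamma_1$, then $\|\delta\|\ge1/2$ and $\|T_4/b+(\delta^2)^2\|_*\lesssim\gamma_1+\theta$. By Lemma 5.1(b), the net contains a matrix as close to $\delta\delta^T$ as we wish. Its top eigenpair yields a pair of type (b) within $\gamma$ of $z^*$.
- Otherwise $\|\delta\|\|\Gamma\|\ge\gamma_1^2$. By Lemma 5.1(a), the net contains a vector $u$ for which $\|u-\delta\|$ is as small a constant as we wish. By Lemma 5.2, the corresponding pair of type (c) has quadratic part within $O((\|u-\delta\|+\theta)/\gamma_1)$ of $\Gamma$.

In each case some listed pair is within $\gamma$ of $z^*$.

*The Jacobian.* In this paragraph $(\delta,\Gamma)$ is any point with $r\in[1/4,2]$, and $a,b,\Delta$ are defined using $\hat w$. The derivative of $F$ in the direction $h=(u,A)$ is $(f,g)$, where
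$$f=\Gamma u+\delta A,\qquad g=(8a\Gamma-4b\delta^2)\,\delta u+(6\Gamma+4a\delta^2)A. \tag{4}$$
The determinant of this $2\times2$ system of polynomials is
$$J=6\Gamma^2-4a\delta^2\Gamma+4b\delta^4=6\Delta^2+2\delta^4=6\Big(\Delta+\frac{i\delta^2}{\sqrt3}\Big)\Big(\Delta-\frac{i\delta^2}{\sqrt3}\Big).$$
By (1) over $\mathbb C$, $\|J\|\gtrsim\|\Delta\|^2+\|\delta\|^4\gtrsim1$. Cramer's rule gives
$$Ju=(6\Gamma+4a\delta^2)f-\delta g,\qquad JA=\Gamma g-(8a\Gamma-4b\delta^2)\delta f .$$
Applying (1) again, $\|h\|\lesssim\|f\|+\|g\|$. Thus the smallest singular value of $DF$ is bounded below by a universal constant.

*Iteration.* Every term in (4) is a product with a quadratic factor. Hence $|\langle E,DF(z)h\rangle|\lesssim\theta\|h\|$ for all $z$ near $z^*$ and all $h$. By (1),
$$\|F(z^*)-F(z)-DF(z)(z^*-z)\|\lesssim\|z-z^*\|^2 .$$
The normal equations now show that one step of Algorithm 2 produces $z'$ with
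$$\|z'-z^*\|\le C(\theta+\|z-z^*\|^2).$$
Choose $\gamma\le1/(2C)$ and $c_1\le\gamma/(2C)$. The iterates stay within $\gamma$ of $z^*$, and the final error is at most $2C\theta+\gamma/n\lesssim\theta$. ∎

### 5.3 Proof of Theorem 3.3

Let $M_w(\delta,\Gamma)$ denote the mixture with parameters $w,\delta,\Gamma$, mean $0$ and covariance $I$. Its components are $N(\xi\delta,I+\xi\Delta-p\delta^2)$, where $\xi=-w$ with probability $1-w$ and $\xi=1-w$ otherwise.

**Lemma 5.3.** *Let $\rho$ be below a universal constant. Suppose $\|\delta\|,\|\delta'\|\le\rho$ and $\|\Gamma\|,\|\Gamma'\|\le\rho^2$. If $\|\delta-\delta'\|\le\vartheta\rho$ and $\|\Gamma-\Gamma'\|\le\vartheta\rho^2$, then*
$$\mathrm{TV}\big(M_w(\delta,\Gamma),M_w(\delta',\Gamma')\big)\lesssim p\|\delta\Gamma-\delta'\Gamma'\|+p\vartheta\rho^4 .$$

By Theorem 3.1 and (R3), $\mathrm{TV}(P,M_w(\delta,\Gamma))\lesssim\epsilon_0$. We use a fine hint for $w$, which costs $O(1/n)$ in TV.

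Put $\eta=16\epsilon_0/p$. If $r^3\le\eta$, Lemma 5.3 shows that $N(0,I)$ is a valid output. Otherwise rescale by $\hat r$ as in Section 5.2, and set
$$\nu=\eta/\hat r^3,\qquad\theta=\eta/\hat r^4,\qquad\bar\theta=\min\{\theta,1\}.$$
Then $\nu\le\theta$ and $\|T_3-\delta\Gamma\|_*\le\nu$. It suffices to find, in the rescaled units, a pair with
$$\|\delta'-\delta\|+\|\Gamma'-\Gamma\|\lesssim\bar\theta,\qquad\|\delta'\Gamma'-\delta\Gamma\|\lesssim\nu. \tag{5}$$
Indeed, after undoing the scaling, Lemma 5.3 with $\rho\asymp\hat r$ gives TV error $O(p\eta)=O(\epsilon_0)$. The constants in (5) will not depend on $c_0$, so $c_0$ can be chosen last.

Let $\tau,K$ be the constants of Lemma 5.1 for $\gamma=1/4$, and let $c_2\le c_1$ be a small constant.

*Step 1.* We either achieve (5) directly or find $\delta'$ such that
$$\|\delta'-\delta\|\le\|\delta\|/2,\qquad\|\delta'-\delta\|+\nu\lesssim\bar\theta\|\delta\|. \tag{6}$$

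Suppose first that $\theta>c_2$. If $\|\delta\|\|\Gamma\|\le\nu/\tau$, then $(0,0)$ satisfies (5). Otherwise Lemma 5.1(a) places $\delta$ within $\|\delta\|/4$ of a known $K$-dimensional space. A hint of $O(\log n)$ bits for the coordinates of its projection gives (6).

Suppose next that $\theta\le c_2$. Theorem 3.2 gives $(\delta_0,\Gamma_0)$ within $O(\theta)$ of $(\delta,\Gamma)$. If $\|\delta\|\ge1/2$, take $\delta'=\delta_0$. If not, then $\|\Gamma\|\ge1/4$, and we take $\delta'=\arg\min_u\|T_3-u\Gamma_0\|$. In both cases, using Lemma 5.2 in the second,
$$\|\delta'-\delta\|\lesssim\nu+\theta\|\delta\| .$$
If $\theta\|\delta\|\le\nu$, then $(\delta',\Gamma_0)$ satisfies (5). Otherwise (6) holds.

*Step 2.* Start with $\beta=1$, so that $\|\delta-\delta'\|\le\beta$. Let $\delta_\perp$ and $\Gamma_\perp$ be the restrictions of $\delta$ and $\Gamma$ to the hyperplane orthogonal to $\delta'$. Stop if $\|\delta_\perp\|\|\Gamma_\perp\|\le\nu/\tau$.

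Otherwise apply Lemma 5.1(a) to the restriction of $T_3$, which is within $\nu$ of $\delta_\perp\Gamma_\perp$. This gives a $K$-dimensional space $V$ with $\mathrm{dist}(\delta_\perp,V)\le\beta/4$. Since $\delta_\perp$ is also the restriction of $\delta-\delta'$,
$$\mathrm{dist}(\delta-\delta',\,V+\mathbb R\delta')\le\beta/4 .$$
Take a $\beta/4$-net, containing $0$, of the ball of radius $\beta$ in $V+\mathbb R\delta'$. It has constant size. The hint selects the point nearest to $\delta-\delta'$, and we add it to $\delta'$. The new error is at most $\beta/2$ and is no larger than the old one, so (6) persists. Halve $\beta$ and repeat.

The loop stops after $O(\log n)$ rounds, because $\|\delta_\perp\|\le\beta$ and $\nu\ge1/n$. Each round uses $O(1)$ hint bits.

*Step 3.* The cubic $\delta\Gamma-\delta_\perp\Gamma_\perp$ vanishes on the hyperplane $\delta'=0$. It therefore equals $\delta'\Gamma''$ for some quadratic form $\Gamma''$. Let $\Gamma'=\arg\min_A\|T_3-\delta'A\|$.

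Since $\|T_3-\delta'\Gamma''\|_*\lesssim\nu$, Lemma 5.2 gives $\|\delta'\Gamma'-\delta\Gamma\|\lesssim\nu$. Then (1) and (6) give
$$\|\delta'\|\|\Gamma'-\Gamma\|\lesssim\nu+\|\delta'-\delta\|\lesssim\bar\theta\|\delta\| .$$
As $\|\delta'\|\ge\|\delta\|/2$, this proves (5). ∎

### 5.4 Proof of Theorem 3.4

For a slab $(v,y,s^2)$, define the *spread* of a distribution $N$ as $e(N)=\mathbb E_N(\langle v,X\rangle-y)^2$. Call the slab *good for $N$ against $N'$* if $e(N)\le s^2/\Lambda$ and $e(N')\ge\Lambda s^2$.

**Lemma 5.4.** *If $g$ is good for the Gaussian $N$ against the Gaussian $N'$, then*
$$\mathbb E_Ng\ge1-1/\Lambda,\qquad\mathbb E_{N'}g\le\Lambda^{-1/2},\qquad e(N_g)\le2s^2/\Lambda,\qquad e(N'_g)\ge s^2/2 .$$

**Lemma 5.5.** *Let $N,N'$ be Gaussians, let $G$ be a filter, and put $\varrho=\mathbb E_NG$. Each bound below holds when its right side is below a universal constant.*

*(a) $\mathrm{TV}(N_G,N'_G)\lesssim\log(\mathrm e/\varrho)\,\mathrm{TV}(N,N')$.*

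*(b) If $\varrho\ge1-1/324$, then $N'/G$ normalizes to a Gaussian $N''$, and $\mathrm{TV}(N'',N)\lesssim\mathrm{TV}(N',N_G)$.*

We choose the hints round by round. The filter in each round then depends only on earlier batches. Conditionally on the past and on their number, the retained points are independent draws from $P_G$. Each probabilistic statement below fails with probability $O(n^{-3})$.

We will show that every slab is good for the component being estimated against the other. By Lemma 5.4, each slab then multiplies the odds of the other component by at most $2\Lambda^{-1/2}$. So each algorithm stops within $O(\log n/\log\log n)$ rounds.

It also follows that the target component is retained with probability $1-o(1)$. By Lemma 5.5(b), dividing by $G$ at the end costs only a constant factor.

A round that adds a slab uses $O(\log\log n)$ hint bits. For the hint $\hat r$ in Algorithm 3, note that $c_0^2\le r^2\lesssim\sqrt d/w_G\lesssim n$. A final round uses $O(\log n)$ bits. The total is $O(\log n)$.

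**Proof of part (a).** Throughout Algorithm 3, $w_G\le1/2$ and at least $n/(8\log^2n)$ points of each batch are retained. If $w_G\le L^3\epsilon_0$, then (R1) with $\alpha=4L^3\epsilon_0$ gives the required accuracy. Otherwise Theorem 3.1 applies to $P_G$.

If $r<c_0$, both covariances lie between $I/2$ and $2I$, and the means are within $c_0$ of each other. The two spreads along any $(v,y)$ are then within a constant factor. By Lemma 5.4, this cannot happen after a good slab. So this case occurs only in the first round, where Theorem 3.3 applies to $P$ itself.

Now let $r\ge c_0$. Theorem 3.2 applies with
$$\theta\asymp\epsilon_0/w_G+\theta_1\lesssim L^{-3},$$
where $\theta_1$ is the precision of the weight hint. Since $w_G\le1/2$, Theorem 3.1 also gives $\Sigma_1+\mu_1^2\preceq3I$.

*Cases (A) and (B).* We have $\Sigma_2+\delta^2=\Sigma_1+W$, and hence $W\succeq\delta^2-3I$. Thus $\|\delta\|^2\le\|W\|+3$ and $\|\Gamma\|\le\|W\|+\|\delta\|^2$. Since $r^2>L$, it follows that $\|W\|\asymp r^2$. Moreover, $\|\hat W-W\|\lesssim L^{-3}r^2$.

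In case (A), $\|W\|_{op}>\sqrt L$ must be the largest eigenvalue of $W$. Therefore $v^TWv\ge\sqrt L/2$. The first component has spread at most $3$. The second has spread
$$v^T\Sigma_2v+\langle v,\mu_2\rangle^2\ge\tfrac12v^TWv-3\ge3\Lambda^2 .$$
The slab is good.

In case (B), both $\Sigma_i+\mu_i^2$ have operator norm $O(r^2/\sqrt L)$. The score $Q(x)=x^T\hat Wx/\|\hat W\|$ therefore has standard deviation $O(r^2/\sqrt L)$ under each component. Its two means differ by
$$\frac{\langle\hat W,\,W+\delta\mu_1^T+\mu_1\delta^T\rangle}{\|\hat W\|}\gtrsim r^2 .$$
A threshold near their midpoint can be specified with $O(\log n)$ bits. It misclassifies a fresh point with probability $O(\exp(-c\sqrt L))\le n^{-10}$. The selected points are then exactly those drawn from $N_{1,G}$, and (R1) applies.

*Cases (C) and (D).* Here $\mu_1=\mu-w_G\delta$ and $\Sigma_1=S-p\delta^2-w_G\Delta$. Theorems 3.1 and 3.2 give
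$$\|\hat\mu_1-\mu_1\|+\|\hat\Sigma_1-\Sigma_1\|\lesssim L(\epsilon_0+w_G\theta)\lesssim L(\epsilon_0+\theta_1).$$

In case (C), $\theta_1=1/n$ and $\Sigma_1\succeq I/L$. By (R3), the TV error is $O(L^2\epsilon_0)$.

In case (D), the parameter error is $O(L^{-2})$, so the first component has spread at most $3/L$. The mixture has spread at least $v^TSv\ge0.9$. Since $w_G\le1/2$, the second component has spread at least $1$. The slab is good. This proves (a).

**Proof of part (b).** Let $Z=\mathbb E_PG$. Good slabs ensure that $w_G\ge w$ and $Zw_G\ge w/2$. Each batch retains $m\gtrsim nZ/\log^2n$ points.

If $1-w_G\le\epsilon_0$, apply (R1) with $\alpha\asymp\epsilon_0/\sqrt w$. Its sample-size condition holds because $Z\ge w/2$ and $C_0$ is large. The error is within the claimed bound.

Otherwise $\mathbb E_{N_1}G\ge Z(1-w_G)\ge w\epsilon_0/2\ge1/n$. Lemma 5.5(a) gives $\mathrm{TV}(\hat N_{1,G},N_{1,G})\lesssim\epsilon_1\log n$.

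Formula (2) is affine equivariant, so we may analyze it in coordinates where $H=I$ and $\mu_1=0$. There $\Sigma_1,\Sigma_2\preceq I$ and $\|\delta\|\le1$. By (R3),
$$\|\hat\mu_1-\mu_1\|+\|\hat\Sigma_1-\Sigma_1\|\lesssim\epsilon_1\log n .$$

The first two population moments are $w_G\delta$ and $\Sigma_1+w_G(\Delta+\delta^2)$. Truncate at $\|X\|^2\asymp d\log n$ and apply Hoeffding's inequality in Hilbert space (Pinelis, 1994). The empirical versions of these moments have Frobenius error $O(d\log^{3/2}n/\sqrt m)\le\epsilon_0/\sqrt Z$.

With the exact weight, the error of (2) is therefore of order at most
$$\frac{\epsilon_0/\sqrt Z+\epsilon_1\log n}{w_G}\lesssim\frac{\epsilon_1\log n}{w}\le L^{-2}.$$
A relative error $\theta_1$ in the weight adds $O(\theta_1)$ in operator norm and $O(\theta_1\sqrt d)$ in Frobenius norm.

In case (E), $\theta_1=1/n$ and $\Sigma_2\succeq I/L$. By (R3), the TV error is $O(L\epsilon_1\log n/w)$.

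In case (F), all operator-norm errors are $O(L^{-2})$. Hence $\|v\|=1+o(1)$, and the second component has spread at most $3/L$. The first component has spread at least
$$v^T\Sigma_1v+\tfrac12\langle v,\delta\rangle^2-o(1)\ge\tfrac12v^T(H-\Sigma_2)v-o(1)\ge\tfrac13 .$$
The slab is good. This proves (b). ∎

### 5.5 Proof of Theorem 3.5

Run Algorithm 3. If it returns a mixture, keep that mixture. If $w<L^3\epsilon_1$, keep $\hat N_1$. Otherwise run Algorithm 4 and keep $(1-\hat w)\hat N_1+\hat w\hat N_2$, with a fine hint for $w$.

By Theorem 3.4, some hint string yields TV error $O(L^3\epsilon_1)$. There are $n^{O(1)}$ hint strings, and each run takes polynomial time on the same $O(\log n)$ batches. Apply (R2) to the outputs on one further batch, with $\epsilon=\epsilon_0$ and $\beta=n^{-2}$. The selected mixture has error $O(L^3\epsilon_1)$, which is the stated bound. ∎

## 6 Proofs of Technical Lemmas

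**Proof of Lemma 5.1.** Normalize $\|u\|=\|A\|=1$, and let $T_0$ be $uA$ or $A^2$. Since $\|T_0\|\le1$, its $(K+1)$th singular value is at most $K^{-1/2}$. The contraction of $T_0$ with any unit element orthogonal to $V$ therefore has norm at most $\tau'=K^{-1/2}+2\tau$.

(a) Let $v\perp V$ be a unit vector, let $\partial$ be the derivative along $v$, and put $\alpha=\langle u,v\rangle$. The three forms
$$\partial T_0=\alpha A+u\,\partial A,\qquad\partial^2T_0=2\alpha\,\partial A+u\,\partial^2A,\qquad\partial^3T_0=3\alpha\,\partial^2A$$
have norm $O(\tau')$. Reading from right to left gives $|\alpha||\partial^2A|\lesssim\tau'$, then $\alpha^2\|\partial A\|\lesssim\tau'$, and finally $|\alpha|^3\lesssim\tau'$.

(b) Let $B\perp V$ be a unit quadratic form and put $\alpha=\langle A,B\rangle$. The contraction of $T_0$ with $B$ is $(\alpha A+2ABA)/3$, where $ABA$ is the matrix product. Work in an eigenbasis of $A$, with eigenvalues $\lambda_i$. The vector with entries $\alpha\lambda_i+2\lambda_i^2B_{ii}$ has norm at most $3\tau'$.

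Pair it with $y_i=\lambda_i/(\lambda_i^2+\tau')$, and put $D=\sum_i\lambda_iy_i$. Since $\alpha=\sum_i\lambda_iB_{ii}$, the pairing equals
$$\alpha(D+2)-2\tau'\sum_iy_iB_{ii}.$$
Also $\|y\|^2\le D/\tau'$. Hence $|\alpha|\le5\sqrt{\tau'D}/(D+2)\le2\sqrt{\tau'}$.

In both parts, choose $\tau'$ small enough that $|\alpha|\le\gamma$. ∎

**Proof of Lemma 5.2.** The normal equations give
$$\|f(\hat g-g)\|^2=\langle T-fg,\,f(\hat g-g)\rangle\le\|T-fg\|_*\|f\|\|\hat g-g\| .$$
Apply the lower bound in (1) to the left side. ∎

**Proof of Lemma 5.3.** Put $B_\xi=\xi\Delta-p\delta^2$. The Hermite generating function of $M_w(\delta,\Gamma)$ is $\mathbb E_\xi\exp(\xi\delta+B_\xi/2)$. Its part of degree $j$ is
$$\Psi_j=\mathbb E_\xi\sum_{k\le j/2}\frac{(\xi\delta)^{j-2k}(B_\xi/2)^k}{(j-2k)!\,k!}.$$
For small $\rho$, both mixtures have square-integrable densities relative to $N(0,I)$. The Cauchy–Schwarz inequality and Parseval's identity give
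$$4\,\mathrm{TV}^2\le\sum_jj!\,\|\Psi_j-\Psi'_j\|^2 .$$
Here $\Psi_0=1$, $\Psi_1=\Psi_2=0$ and $\Psi_3=p\delta\Gamma/2$.

For $j\ge4$, telescope each product and use (1). Each numerator changes by at most $\vartheta(|\xi|+p)(C\rho)^j$. We have $\mathbb E(|\xi|+p)=3p$, and the multinomial theorem gives $\sqrt{j!}\le3^{j/2}(j-2k)!\,k!$. Thus
$$\sqrt{j!}\,\|\Psi_j-\Psi_j'\|\le p\vartheta(C'\rho)^j .$$
Summing over $j\ge4$ completes the proof. ∎

**Proof of Lemma 5.4.** The inequality $\mathrm e^{-x}\ge1-x$ gives the first claim. The third follows because $g\le1$.

Under $N'$, let $\langle v,X\rangle-y$ have mean $m$ and variance $\sigma^2$, and put $z=m^2/(\sigma^2+s^2)$. Then
$$\mathbb E_{N'}g=\frac{s\,\mathrm e^{-z/2}}{\sqrt{\sigma^2+s^2}}=\frac{s\sqrt{1+z}\;\mathrm e^{-z/2}}{\sqrt{m^2+\sigma^2+s^2}}\le\Lambda^{-1/2}.$$

After filtering, the variance is $\sigma^2s^2/(\sigma^2+s^2)$ and the mean is $ms^2/(\sigma^2+s^2)$. If $\sigma\ge s$, the variance is at least $s^2/2$. Otherwise the squared mean is at least $(\Lambda-1)s^2/4\ge s^2/2$. ∎

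**Proof of Lemma 5.5.** Suppose $N=N(0,I)$ and $q(x)=-x^TEx/2+\langle h,x\rangle+\text{const}$. Then $\mathrm{Var}_N\,q=\|E\|^2/2+\|h\|^2$. If this is small, $\mathrm e^qN$ normalizes to a Gaussian. By (R3) and affine invariance, the TV distance between two Gaussians is comparable to the standard deviation of their log-density ratio under the first, whenever either is small.

Multiplying or dividing both densities by $G$ changes this ratio only by a constant. It therefore suffices to compare $\mathrm{Var}_N\,q$ with $\mathrm{Var}_{N_G}\,q$ for polynomials $q$ of degree two.

For (a), use $N_G\le N/\varrho$ and take $k=\lceil\log(\mathrm e/\varrho)\rceil$. Hypercontractivity gives
$$\mathrm{Var}_{N_G}\,q\le\varrho^{-1/k}\|q-\mathbb E_Nq\|^2_{L^{2k}(N)}\lesssim k^2\,\mathrm{Var}_N\,q .$$

For (b), put $\bar q=q-\mathbb E_{N_G}q$. Then
$$\mathbb E_N\bar q^2\le\mathrm{Var}_{N_G}\,q+\mathbb E_N[(1-G)\bar q^2]\le\mathrm{Var}_{N_G}\,q+9\sqrt{1-\varrho}\;\mathbb E_N\bar q^2 .$$
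Since $9\sqrt{1-\varrho}\le1/2$, we obtain $\mathrm{Var}_N\,q\le2\,\mathrm{Var}_{N_G}\,q$. ∎
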